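\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{assumption}[equation]{Assumption}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fb}{\overline{\F}_p}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\rbar}{{\overline{r}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
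\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frob}{Frob}

\begin{document}

\title[Deformation Rings of Supercuspidal Type]{The Cohen--Macaulay Property of Deformation Rings of Supercuspidal Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd $p$, we decide which of Kisin's two-dimensional deformation rings for $\Gal(\overline{\Q}_p/\Q_p)$ of supercuspidal type are Cohen--Macaulay, for all regular weights and all residual representations. If the Weil--Deligne representation is fixed, the ring is always Cohen--Macaulay. If only the inertial type and the determinant are fixed, a nonzero ring fails to be Cohen--Macaulay exactly when the type is irreducible and the residual representation is irreducible with projective image the Klein four group. As an application, we obtain an integral $R=\T$ theorem for newforms that are supercuspidal at $p$, and show that it is false in the exceptional case.
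\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines when the two-dimensional potentially crystalline deformation rings of supercuspidal type for $G_{\Q_p}$ are Cohen--Macaulay. We start by defining these rings.

Let $p$ be an odd prime, and let $E/\Q_p$ be a finite extension with ring of integers $\Oh$, uniformizer $\varpi$ and residue field $\F$. Fix a continuous representation
\[
\rbar:G_{\Q_p}\to\GL_2(\F),
\]
an integer $k\ge2$, and an irreducible two-dimensional smooth representation $W$ of the Weil group of $\Q_p$. The restriction $\tau$ of $W$ to inertia is a \emph{supercuspidal inertial type}. It may be reducible or irreducible. We assume that $\det W$ is the Weil--Deligne representation of a de Rham character $\psi$ of Hodge--Tate weight $k-1$ lifting $\det\rbar$.

Kisin \cite{Ki08} constructed a reduced $\Oh$-flat quotient $R_\rbar(k,\tau)$ of the universal lifting ring of $\rbar$. Its $\overline E$-points are the potentially crystalline lifts with Hodge--Tate weights $\{0,k-1\}$, inertial type $\tau$ and determinant $\psi$. It has a reduced $\Oh$-flat quotient $R_\rbar(k,W)$ whose points are the lifts with Weil--Deligne representation $W$. These \emph{extended type} rings go back to \cite{BCDT} and were defined in general by Rozensztajn \cite{Ro15}. The two rings coincide when $\tau$ is reducible. Twisting by powers of the cyclotomic character gives the rings for all other regular weights.

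\begin{definition}
We call $\rbar$ \emph{exceptional} if it is a twist of $\Ind_{G_{\Q_{p^2}}}^{G_{\Q_p}}\epsilon_2^{(p+1)/2}$, where $\epsilon_2$ is a fundamental character of level two. Equivalently, $\rbar$ is irreducible and its projective image is the Klein four group.
\end{definition}

\subsection{Main Theorems}
The Breuil--M\'ezard conjecture gives the cycle of the special fiber of a potentially semistable deformation ring, but a cycle does not see embedded components. The Cohen--Macaulay property excludes them, and it is what one needs in order to prove that global deformation rings have no $p$-torsion. For principal series types there is the following result \cite[Theorem 1.1]{HP}.

\begin{thm}[Hu--Pa\v{s}k\=unas]
Suppose that $\rbar$ has only scalar endomorphisms and, if $p=3$, that it is not a twist of an extension of $1$ by the cyclotomic character. If the inertial type is a sum of two distinct characters that extend to the Weil group, then the potentially crystalline deformation ring is Cohen--Macaulay in every regular weight.
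\end{thm}

For the trivial type, Sander \cite{Sa} found rings that are not Cohen--Macaulay. Emerton and Bao \cite{Bao} showed, under mild hypotheses on $\rbar$, that the crystalline ring becomes Cohen--Macaulay once the trace of Frobenius is adjoined.

Hu and Pa\v{s}k\=unas explain in \cite[\S1]{HP} why their method does not reach supercuspidal types. It needs the unitary completion of a locally algebraic representation to be admissible and irreducible, which is false in that case. For supercuspidal types the generic fibers are described in \cite{Ro20,CDN}. The integral structure has been computed in weight two for tame types \cite{Sav,LMM}, and studied for a few wild types with $p=3$ \cite{BCDT}. To our knowledge the Cohen--Macaulay property has been open in general. We settle it with no condition on the conductor, the weight or $\rbar$.

\begin{thm}\label{thm_extended}
The ring $R_\rbar(k,W)$ is Cohen--Macaulay whenever it is nonzero.
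\end{thm}

\begin{thm}\label{thm_inertial}
Suppose that $R_\rbar(k,\tau)\ne0$.
\begin{enumerate}
\item If $\tau$ is reducible or $\rbar$ is not exceptional, then $R_\rbar(k,\tau)$ is Cohen--Macaulay.
\item If $\tau$ is irreducible and $\rbar$ is exceptional, then $R_\rbar(k,\tau)$ is not Cohen--Macaulay. It does not even satisfy Serre's condition $(S_2)$.
\end{enumerate}
\end{thm}

\begin{remark}
Case (2) occurs for every odd $p$ and every $k$. Indeed, when $\tau$ is irreducible, the reduction of the corresponding type for $\GL_2(\Z_p)$ contains every Serre weight with the right central character. So $R_\rbar(k,\tau)\neq0$ by the Breuil--M\'ezard conjecture, which is known for odd $p$ \cite{Tu}.
\end{remark}

Our last result is global. It concerns a representation $\rhobar:G_\Q\to\GL_2(\F)$ with $\rhobar|_{G_{\Q_p}}=\rbar$.

\begin{assumption}\label{assumption_global}
The representation $\rhobar$ is odd and $\rhobar|_{G_{\Q(\zeta_p)}}$ is irreducible. If $p=5$, the projective image of this restriction is not $A_5$. The character $\psi$ is the restriction of a lift of $\det\rhobar$, again denoted $\psi$, such that $\psi\chi_{\rm cyc}^{1-k}$ has finite order.
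\end{assumption}

Let $\Sigma$ be a finite set of primes containing $p$ and the primes where $\rhobar$ or $\psi$ ramifies. For $*\in\{W,\tau\}$, let $R_\Sigma(k,*)$ be the universal ring for deformations of $\rhobar$ that have determinant $\psi$, are unramified outside $\Sigma$, and factor through $R_\rbar(k,*)$ at $p$. Let $\T_\Sigma(k,*)$ be the $\Oh$-algebra generated by the $T_\ell$ with $\ell\notin\Sigma$, acting on the newforms whose Galois representations are such deformations.

\begin{thm}\label{thm_global}
Suppose that Assumption \ref{assumption_global} holds and $R_\rbar(k,\tau)\ne0$. Then $R_\Sigma(k,W)\to\T_\Sigma(k,W)$ is an isomorphism. So is $R_\Sigma(k,\tau)\to\T_\Sigma(k,\tau)$, unless $\tau$ is irreducible and $\rbar$ is exceptional. In that case $R_\Sigma(k,\tau)$ has nonzero $p$-torsion.
\end{thm}

\subsection{Overview of the Proof}

\subsubsection{Main Construction}
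A Hecke algebra is dual to the lattice of forms with integral $q$-expansion. If that lattice is free over the diamond operators at Taylor--Wiles primes, one can patch the Hecke algebra itself. The result is a cyclic maximal Cohen--Macaulay module, so the deformation ring is Cohen--Macaulay. This argument is due to Emerton and is carried out in \cite[\S3]{Bao} for levels prime to $p$, where freeness comes from $H^1(X,\omega^k)=0$; see also \cite{CG} for the patching of coherent cohomology.

Our task is to prove freeness when the level is wildly ramified at $p$. We use the Kirillov model to define a reflexive sheaf $\cF_k$ on a modular curve of parahoric level, whose sections are integral forms of the given type. (The relation between Kirillov models and $q$-expansions on Igusa varieties is studied by Howe \cite{Ho}.) We then prove that $H^1(\cF_k)=0$. The Serre dual of $\cF_k$ is a sheaf of the same kind in weight $2-k$, and evaluating on a vector of maximal norm shows that this sheaf has no sections modulo $\varpi$. This gives Theorem \ref{thm_extended}.

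\subsubsection{Irreducible Types}
When $\tau$ is irreducible, $R_\rbar(k,\tau)$ is glued from two extended type rings, which are distinguished by an Atkin--Lehner sign. To understand the gluing, we relax the integrality condition on one component of the special fiber of $X_0(p)$, one power of $\varpi$ at a time. Each step contributes a lattice in the kernel of $U_p$ on the Igusa curve. We classify these lattices by means of the automorphisms of a supersingular $p$-divisible group. They form a single chain, and only one member of the chain can have cohomology in both degrees. Its sections are twists of forms of weight $(p+3)/2$ killed by $U_p$, and these forms are exceptional at $p$.

\subsubsection{Organization of the Paper}
In \S\ref{sec_prelim} we reduce to semisimple $\rbar$, globalize it, and describe supercuspidal types. The vanishing theorem is proved in \S\ref{sec_vanishing}, and irreducible types are analyzed in \S\ref{sec_iwahori}. We patch in \S\ref{sec_patching} and deduce the main theorems in \S\ref{sec_applications}.

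\subsection*{Notation and Conventions}
The cyclotomic character $\chi_{\rm cyc}$ has Hodge--Tate weight $1$ and reduction $\epsilon$. Irreducible means absolutely irreducible. Our statements are insensitive to enlarging $E$, and we enlarge it freely, but never in a way that depends on Taylor--Wiles primes. We write $P$ for the subgroup of $\GL_2(\Q_p)$ of matrices with bottom row $(0\ 1)$. We write $U_0\subset P_0\subset B_0$ for the upper unipotent subgroup of $\GL_2(\Z_p)$, the group $P\cap\GL_2(\Z_p)$, and the upper triangular subgroup of $\GL_2(\Z_p)$.

\section{Preliminaries}\label{sec_prelim}

\subsection{Local Deformation Rings}
Put $R=R_\rbar(k,\tau)$. If it is nonzero, it is equidimensional of dimension $5$ and $R[1/p]$ is regular \cite{Ki08}. Let $W'$ be the twist of $W$ by the unramified quadratic character. We recall the following from \cite[\S2]{Ro15}. On each component of $\Spec R[1/p]$ the Weil--Deligne representation is constant, equal to $W$ or $W'$. We have $W\cong W'$ if and only if $\tau$ is reducible. If $\tau$ is irreducible, then $W$ is induced from a ramified quadratic extension.

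Let $\iota\in R[1/p]$ be $1$ on the components of type $W$ and $-1$ on the others. For $i\ge0$ set
\[
R_i:=R[\varpi^i\iota]\subset R[1/p].
\]
If $\tau$ is reducible then $R_i=R$. If $\tau$ is irreducible then $R_0=R_\rbar(k,W)\times R_\rbar(k,W')$.

\begin{prop}\label{prop_semisimple}
Let $*\in\{W,\tau\}$. If $R_{\rbar^{\rm ss}}(k,*)$ is zero or Cohen--Macaulay, then so is $R_\rbar(k,*)$.
\end{prop}

\begin{proof}
We use the algebraization results of Wang-Erickson \cite[\S3, \S\S5--6]{WE}. The framed representations with the same residual pseudorepresentation as $\rbar$ are parametrized by a scheme of finite type over the pseudodeformation ring. This scheme carries an action of $\GL_2$, and its completed local rings at residual representations are the universal lifting rings. In its generic fiber, the locus with given Hodge type, inertial type and determinant is closed and carries a family of $(\varphi,N)$-modules with descent data. The Weil--Deligne representation therefore varies in a family there. It takes at most two values, so it is locally constant.

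Let $\mathcal Z$ be the reduced closure of the locus of type $(k,*)$. It is excellent, $\Oh$-flat and $\GL_2$-stable, and its completed local rings at $\rbar$ and $\rbar^{\rm ss}$ are the two rings in the statement. The non-Cohen--Macaulay locus of $\mathcal Z$ is closed and $\GL_2$-stable. If it contains $\rbar$, then it contains the closure of the orbit of $\rbar$, and hence $\rbar^{\rm ss}$.
\end{proof}

\subsection{Global Deformation Rings}

\begin{thm}[Kisin, Hu--Pa\v{s}k\=unas, Tung]\label{thm_finite}
Under Assumption \ref{assumption_global}, the ring $R_\Sigma(k,\tau)$ is finite over $\Oh$, its generic fiber is reduced, and each of its $\overline E$-points comes from a newform of weight $k$.
\end{thm}

The first two assertions are in \cite[\S1.1, \S8]{HP}; note that $\rhobar$ is modular by \cite{KW}. The local restriction at $p=3$ in \cite{HP} is there only because one case of the Breuil--M\'ezard conjecture was then unknown, and that case is proved in \cite{Tu}. The last assertion is the main theorem of \cite{Ki09b}, in the generality of \cite{Tu}.

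We also use the standard presentation of a global ring over a local one \cite[\S8]{HP}. For $*\in\{W,\tau\}$ and some $g\ge0$,
\begin{equation}\label{eqn_presentation}
R_\Sigma(k,*)\cong R_\rbar(k,*)\br{x_1,\dots,x_g}/(f_1,\dots,f_{g+4}).
\end{equation}

\begin{cor}\label{cor_components}
Under Assumption \ref{assumption_global}, every component of $\Spec R[1/p]$ contains the image of a modular point of $R_\Sigma(k,\tau)$.
\end{cor}

\begin{proof}
Let $\mathfrak p$ be a minimal prime of $R$. By \eqref{eqn_presentation} the ring $R_\Sigma(k,\tau)/\mathfrak p$ has dimension at least one. It is finite over $\Oh$, so it has an $\overline E$-point, and this point is modular.
\end{proof}

\begin{lem}\label{lem_globalization}
Let $\rbar$ be semisimple. After enlarging $\F$, there is an odd dihedral representation $\rhobar$ of $G_\Q$ with $\rhobar|_{G_{\Q_p}}\cong\rbar$ and $\rhobar|_{G_{\Q(\zeta_p)}}$ irreducible, whose conductor $N\ge5$ has the following property. For each prime $\ell\mid N$ we have $\ell\not\equiv1\pmod p$, and $\rhobar|_{G_{\Q_\ell}}$ is the sum of an unramified and a ramified character.
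\end{lem}

\begin{proof}
The representation $\rbar$ is given by a character $\xi_p$ of $\Q_p^\times\times\Q_p^\times$ or of $\Q_{p^2}^\times$. Choose an even integer $m$, prime to $p$, with $\xi_p^m=1$. Let $d\equiv3\pmod4$ be a product of one or two distinct primes that do not divide $3m$ and are non-residues modulo $p$. Put $F=\Q(\sqrt{-d})$, and choose the number of factors of $d$ so that $\xi_p$ is a character of $(F\otimes\Q_p)^\times$. Let $\Gamma=\Oh_F[1/p]^\times$.

We claim that if $\gamma\in\Gamma$ is an $m$-th power in $F(\zeta_m)$, then $\gamma\in\Gamma^m$. Since $\Gal(F(\zeta_m)/F)=\Gal(\Q(\zeta_m)/\Q)$, inflation-restriction gives $\gamma\in cF^{\times m}$ for some $c\in\Q^\times$ that is an $m$-th power in $\Q(\zeta_m)$. Every valuation $v_\ell(c)$ is divisible by $m$. For $\ell\nmid m$ this holds because $\ell$ is unramified in $\Q(\zeta_m)$. For $\ell\mid m$ it holds because $\ell$ is unramified in $F$ and $\gamma$ is a unit at $\ell$. As $-1$ is not an $m$-th power in $\Q(\zeta_m)$, the claim follows.

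By Kummer theory, $\Gal(F(\zeta_{mp},\Gamma^{1/m})/F(\zeta_m))$ surjects onto $\Hom(\Gamma,\mu_m)$. This Galois group is generated by the elements that move $\zeta_p$. By Chebotarev's theorem, $\xi_p^{-1}|_\Gamma$ is therefore a nonempty product of nontrivial power residue symbols, at degree one primes of $F$ lying over distinct primes $\ell\nmid dmp$ with $\ell\not\equiv1\pmod p$. The product of $\xi_p$ with these symbols is a character of $\mathbf C^\times\times(F\otimes\Q_p)^\times\times\prod_{v\nmid p}\Oh_{F,v}^\times$ that is trivial on $\Gamma$. It extends to an id\`ele class character $\xi$ with values in $\Fb^\times$. Take $\rhobar=\Ind\xi$. It is irreducible on $G_{\Q(\zeta_p)}$ because $F\not\subset\Q(\zeta_p)$ and the ratio of $\xi$ to its conjugate is ramified at the auxiliary primes.
\end{proof}

Given this $\rhobar$, we can lift $\det\rhobar$ to a global character, of finite order up to $\chi_{\rm cyc}^{k-1}$, that agrees with $\psi$ on inertia at $p$. The two differ on $G_{\Q_p}$ by the square of an unramified character congruent to $1$. Twisting $W$ by that character does not change the deformation rings. So we may arrange that Assumption \ref{assumption_global} holds.

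\subsection{Supercuspidal Types}
From now on $\psi\chi_{\rm cyc}^{1-k}$ has finite order. Let $\pi$ be the supercuspidal representation of $\GL_2(\Q_p)$ corresponding to $W$. We normalize it so that a newform of weight $k$ has Weil--Deligne representation $W$ at $p$ exactly when its unitary local component is $\pi$ \cite{Sai}.

By \cite[\S15, \S20]{BH} we have $\pi=\cInd_{\widetilde J}^{\GL_2(\Q_p)}\lambda$, where $\widetilde J$ is the normalizer of $J$ and
\[
J=\begin{cases}\GL_2(\Z_p)&\text{if $\tau$ is reducible,}\\ \text{the upper Iwahori subgroup}&\text{if $\tau$ is irreducible.}\end{cases}
\]
We call the second case the \emph{Iwahori case}. There $\widetilde J$ is generated by $J$ and $\Pi=\left(\begin{smallmatrix}0&1\\p&0\end{smallmatrix}\right)$. The representation $\lambda$ has finite image. An irreducible representation of $\GL_2(\Q_p)$ contains $\lambda|_J$ if and only if it is an unramified twist of $\pi$, and then it contains $\lambda|_J$ once \cite{He}.

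We view $\lambda$ inside the Kirillov model $\pi=C_c^\infty(\Q_p^\times)$, formed with an additive character of kernel $\Z_p$.

\begin{lem}\label{lem_basis}
There are an integer $n\ge1$ and a basis $(e_a)$ of $\lambda$, indexed by the cosets $a\in p^{-n}\Z_p^\times/\Z_p$, such that $e_a$ has support $a$ and its nonzero values are $p$-power roots of unity.
\end{lem}

\begin{proof}
We have $\GL_2(\Q_p)=P\widetilde J$ and $P\cap\widetilde J=P_0$, so $\pi|_P=\cInd_{P_0}^P\lambda$. As $\pi|_P$ is irreducible, so is $\lambda|_{P_0}$. The group $U_0$ acts nontrivially on $\lambda$, since otherwise $\pi$ would have a nonzero Jacquet module. Hence the characters of $U_0$ in $\lambda$ form one $P_0$-orbit, consisting of the characters of some order $p^n>1$. In the Kirillov model the corresponding eigenvectors are supported on the cosets $a$.

By Clifford theory each eigenspace of $\lambda$ is irreducible under its stabilizer $(1+p^n\Z_p)\ltimes U_0$. This group acts on it through an abelian pro-$p$ quotient, so the eigenspace is a line. Since $1+p^n\Z_p$ is transitive on $a$, a generator taking the value $1$ somewhere has the required values.
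\end{proof}

Thus $U_0$ acts on the $e_a$ by distinct nontrivial characters, and $P_0$ permutes them transitively up to $p$-power roots of unity. The dual basis $(e_a^\vee)$ of $\lambda^\vee$ has the same two properties. We give $\lambda$ and $\lambda^\vee$ the sup norms $|\cdot|$ for these bases. These norms are invariant under $B_0$, but need not be invariant under $J$.

\section{A Vanishing Theorem}\label{sec_vanishing}

\subsection{Setup}\label{subsec_setup}
Fix a tame level $K^p$ with $K_1(M)\subseteq K^p\subseteq K_0(M)\cap K_1(N)$, where $N\ge5$, $N\mid M$ and $p\nmid M$. Let $X/\Oh$ be the Deligne--Rapoport model of the compact modular curve of level $K^pJ$, in the form for which the cusp $\infty$ is rational. It is a normal Gorenstein surface with reduced special fiber. Let $X_\infty$ be the component of the special fiber through $\infty$. In the Iwahori case there is a second component $X_0$, which meets $X_\infty$ at the supersingular points. Let $C$ be the divisor of cusps, let $\omega_X$ be the relative dualizing sheaf, and put $\cM=\omega_X(C)$. This line bundle has positive degree on $X_\infty$.

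Choose an open subgroup $J'\subseteq\ker(\lambda|_J)$ that is normal in $\widetilde J$ and trivial modulo $p$. Choose $\mu$ with $J'\supseteq1+p^\mu M_2(\Z_p)$, and assume that $E$ contains $\sqrt p$ and $\zeta_{p^\mu}$. Let $f:Y\to X$ be the normalization of $X$ in the modular curve of level $K^pJ'$ over $E$. The group $\widetilde J$ acts on $X$ and $Y$, and $\Pi$ exchanges $X_\infty$ and $X_0$. Using $\sqrt p$, we normalize its action on the Hodge bundle $\omega$ over $Y_E$ so that the Kodaira--Spencer isomorphism $\omega^2\cong f^*\cM$ is equivariant. This is the unitary normalization.

Each irreducible component $y$ of the special fiber of $Y$ defines an absolute value $|\cdot|_y$ on rational functions. For a rational section $h$ of $\omega^j$, we define $|h|_y$ to be the square root of the norm of $h^2$, measured against a generator of $f^*\cM^j$ at $y$. The group $\widetilde J$ permutes the components $y$ transitively and respects these norms.

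The Tate curve gives $q$-expansions in $E((q^{1/p^\mu}))$. The Gauss norm of the $q$-expansion is $|\cdot|_{y_\infty}$ for a component $y_\infty$ over $X_\infty$. Let $L\subset L'$ be the completions of the function fields at $X_\infty$ and $y_\infty$. The universal elliptic curve has good ordinary reduction over $L$, and its connected-\'etale sequence gives the following standard facts \cite[Chapter 13]{KM}.
\begin{enumerate}
\item[(O1)] The group $\Gal(L'/L)$ lies between the images of $U_0$ and $B_0\cap\SL_2(\Z_p)$. The field $L_1=(L')^{U_0}$ is unramified over $L$.
\item[(O2)] The $B_0$-orbit of $y_\infty$ consists of the components over $X_\infty$ on which the level structure matches the standard line with the connected part of the $p$-divisible group. They meet the remaining components only above supersingular points.
\end{enumerate}

For $j\in\Z$ define a vector bundle on $X_E$, and a norm on its rational sections, by
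\[
\cV_j=\sHom_J(\lambda,f_*\omega^j),\qquad |s|=\max_a|s(e_a)|_{y_\infty}.
\]
The exponents in the $q$-expansion of $s(e_a)$ lie in the class $a$ modulo $\Z$. Hence $|s|\in|E|$ and
\begin{equation}\label{eqn_orthogonal}
\Bigl|s\Bigl(\sum_av_ae_a\Bigr)\Bigr|_{y_\infty}=\max_a|v_a|\,|s(e_a)|_{y_\infty}.
\end{equation}
Replacing $y_\infty$ by another component in its $B_0$-orbit does not change $|s|$. In the Iwahori case we put $(ws)(v)=\Pi\cdot s(\Pi^{-1}v)$. The operator $w$ covers the Atkin--Lehner automorphism of $X$, and $|w^2s|=|s|$.

\begin{definition}
Let $\cF_j$ be the extension of $\cV_j$ to $X$ defined by the condition $|s|\le1$ along $X_\infty$ and, in the Iwahori case, $|ws|\le1$ along $X_0$. In the Iwahori case and for $i\in\Z$, let $\cF^i$ be the extension of $\cV_k$ defined by $|s|\le1$ and $|\varpi^iws|\le1$. In both cases we write $\cF^0=\cF_k$. The sheaves $\cV'_j$ and $\cF'_j$ are defined in the same way from $\lambda^\vee$.
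\end{definition}

Each of these sheaves is specified by a lattice at each generic point of the special fiber. So they are coherent and reflexive, and hence maximal Cohen--Macaulay.

\subsection{Duality and Vanishing}

\begin{prop}\label{prop_duality}
The pairing $\langle s,s'\rangle=\sum_as(e_a)s'(e_a^\vee)$ identifies $\cF'_{2-k}$ with $\sHom(\cF_k,\omega_X)$.
\end{prop}

\begin{proof}
Both sheaves are reflexive, so it is enough to work in codimension one. On $X_E\setminus C$ the map $f$ is a $J/J'$-torsor and the pairing is perfect.

The inertia group at a cusp is $\widetilde J$-conjugate to the image of $U_0$, so it has no invariants in $\lambda$. In terms of a local parameter $z$, the bundle $\cV_k$ then has a basis of the form $z^{\alpha}$ with $0<\alpha<1$, and $\cV'_{2-k}$ has the matching basis $z^{1-\alpha}$. So the pairing is perfect with values in $\omega^2(-C)=\Omega^1$.

At $X_\infty$, trivialize $\omega$ and use (O1) to write
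\[
\cV_k\otimes L_1=\Hom_{U_0}(\lambda,L')=\bigoplus_aL'_a,
\]
where $L'_a$ is the eigenspace of $U_0$ in $L'$ attached to $a$. It is a line over $L_1$, spanned by an element of norm one because $|L'|=|E|$. The same holds for $\cV'_{2-k}$, with $-a$ in place of $a$. So the two unit balls pair perfectly over $\Oh_{L_1}$. They are Galois stable and $L_1/L$ is unramified. They therefore descend to the unit balls over $L$, and these pair perfectly as well. The statement at $X_0$ follows by applying $w$.
\end{proof}

\begin{thm}\label{thm_vanishing}
For every $k\ge2$ we have $H^1(X,\cF_k)=0$.
\end{thm}

\begin{proof}
By Nakayama's lemma it suffices to treat $\cF_k/\varpi$. Since $\cF_k$ is maximal Cohen--Macaulay, the formation of $\sHom(\cF_k,\omega_X)$ commutes with reduction modulo $\varpi$. By Serre duality we must show that $H^0(\cF'_j/\varpi)=0$ for $j=2-k\le0$.

Take a nonzero vector of $\lambda^\vee$, choose an element of maximal norm in its finite $\widetilde J$-orbit, and rescale. This gives $v=\sum v_ae_a^\vee$ with
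\begin{equation}\label{eqn_maximal}
|v|=1\quad\text{and}\quad|gv|\le1\ \text{ for all }g\in\widetilde J.
\end{equation}
Let $s$ be a section of $\cF'_j$ over an open set $\mathcal U$, and let $y$ be a component meeting $f^{-1}(\mathcal U)$. Choose $g$ taking $y$ to $y_\infty$, with $g\in J$ or $g\in\Pi J$. Then $|s(v)|_y$ equals $|s(gv)|_{y_\infty}$ or $|(ws)(gv)|_{y_\infty}$, respectively. In either case it is at most one. As $Y$ is normal, $s(v)^2$ is a regular section of $f^*\cM^j$ on $f^{-1}(\mathcal U)$. Its restriction to the reduced curve $y_\infty$ depends only on $s$ modulo $\varpi$.

A global section $\overline s$ of $\cF'_j/\varpi$ therefore gives a global section of $f^*\cM^j$ on the proper integral curve $y_\infty$. If $j<0$, this section vanishes because the degree is negative. If $j=0$, the reduction of $s(v)$ is constant. Its $q$-expansion has no integral exponents, so it vanishes too.

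Let $s$ lift $\overline s$ at the generic point of $X_\infty$. We have shown that $|s(v)|_{y_\infty}<1$. By \eqref{eqn_orthogonal}, $|s(e_a^\vee)|_{y_\infty}<1$ whenever $|v_a|=1$. Every $P_0$-translate of $v$ also satisfies \eqref{eqn_maximal}, and $P_0$ is transitive on the indices $a$. Hence $|s|<1$, that is, $\overline s$ vanishes at the generic point of $X_\infty$. In the Iwahori case the same argument applies to $w\overline s$. Since $\cF'_j/\varpi$ has no embedded points, $\overline s=0$.
\end{proof}

\subsection{Hecke Algebras}
Put $S=H^0(X_E,\cV_k)$ and $S^\circ=\{s\in S:|s|\le1\}$. The automorphic representations contributing to $S$ are the cuspidal ones of weight $k$, with $K^p$-fixed vectors, whose component at $p$ is an unramified twist of $\pi$. Fourier coefficients are products of local Whittaker functions, and an unramified character is constant on $p^{-n}\Z_p^\times$. Thus for $s\in S$ there are scalars $c_r(s)\in E$ with
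\[
s(v)=\sum_{p\nmid r}v(r/p^n)\,c_r(s)\,q^{r/p^n}\qquad(v\in\lambda).
\]
Replacing $v$ by the new vector $\mathbf 1_{\Z_p^\times}$ shows that $\phi(s)=\sum_rc_r(s)q^r$ is a classical cusp form of weight $k$. The map $\phi$ is injective and commutes with the Hecke operators away from $p$. In particular
\[
c_r(s)=c_1(T_rs)\quad\text{and}\quad|s|=\sup_r|c_r(s)|.
\]
Let $\T$ be the $\Oh$-algebra of endomorphisms of $S$ generated by the diamond operators and the $T_r$ with $p\nmid r$, where $T_\ell=U_\ell$ for $\ell\mid M$. It preserves $S^\circ$.

\begin{prop}\label{prop_hecke}
The pairing $(T,s)\mapsto c_1(Ts)$ identifies $\T$ with $\Hom_\Oh(S^\circ,\Oh)$. In the Iwahori case we have $w\in\T[1/p]$, and the pairing identifies $\T+\varpi^iw\T$ with $\Hom_\Oh(H^0(X,\cF^i),\Oh)$.
\end{prop}

\begin{proof}
The pairing between $\T[1/p]$ and $S$ is nondegenerate, because $\phi$ is injective and $\T$ is commutative. So the dual of $S$ is free of rank one over $\T[1/p]$. As $w$ commutes with $\T$, it lies in $\T[1/p]$. Finally, $|s|\le1$ if and only if $c_1(\T s)\subseteq\Oh$. Applying this to $s$ and to $\varpi^iws$ gives both identifications.
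\end{proof}

\section{The Iwahori Case}\label{sec_iwahori}
In this section $\tau$ is irreducible. We have $H^0(X,\cF^i)=S^\circ$ for large $i$, and we determine how long the vanishing of $H^1(X,\cF^i)$ persists as $i$ grows.

\subsection{Lattices in the Kernel of \texorpdfstring{$U_p$}{Up}}
Let $\cI\subset\F((q))$ be the function field of the Igusa curve over $X_\infty$; see \cite[\S5]{Gr}. This covering has group $\F_p^\times$. It is totally ramified at the supersingular points and \'etale elsewhere. We have $\cI=\bigoplus\cI^\kappa$, where $\kappa$ runs over $\Z/(p-1)$ and $\cI^\kappa$ consists of the $q$-expansions of rational sections of $\omega^\kappa$. Such a section is regular when the function has poles of order at most $\kappa$ at the supersingular points and no other poles.

At a supersingular point over $\Fb$, choose a uniformizer $t$ on the Igusa curve such that $u=t^{p-1}$ is a uniformizer on $X_\infty$. Then
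\begin{equation}\label{eqn_local}
\cI^\kappa\subset t^{-\kappa}\Fb((u))\quad\text{and}\quad dq/q\in t^p\,\Fb\br{u}^\times\,dt.
\end{equation}
Elsewhere $dq/q$ has no zeros, and it has simple poles at the cusps. The derivation $\theta=q\,d/dq$ satisfies $\theta^p=\theta$. It raises weights by $2$ and supersingular pole orders by at most $p+1$. Let $\cD^\kappa\subset\cI^\kappa$ be the kernel of $U_p$, that is, the subspace where $\theta^{p-1}=1$. An element of $\cD^\kappa$ that is regular at a cusp vanishes there.

We define two kinds of sheaves on $X_\infty$. Their local sections are functions that are regular away from the supersingular points.
\begin{itemize}
\item For $\kappa\in\Z$, the sheaf $\cB_\kappa$ consists of the $g\in\cD^\kappa$ with supersingular poles of order at most $\kappa$.
\item For a fixed class $\kappa_0\in\Z/(p-1)$ and an integer $m\equiv\kappa_0\pmod2$, the sheaf $\cL_m$ consists of the $g\in\cD^{\kappa_0}$ such that every $\theta^jg$ has supersingular poles of order at most $pm$.
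\end{itemize}
They are coherent when functions on $X_\infty$ act through their $p$-th powers. The space $H^0(\cB_\kappa)$ is the kernel of $U_p$ on mod $p$ cusp forms of weight $\kappa$. It is zero for $\kappa\le0$.

\begin{lem}\label{lem_B_duality}
The sheaves $\cB_\kappa$ and $\cB_{p+3-\kappa}$ are Serre dual.
\end{lem}

\begin{proof}
Let $\mathcal C$ be the Cartier operator. The Frobenius pushforwards of $\omega^\kappa(-C)$ and $\omega^{2-\kappa}$ are Serre dual under $(g,g')\mapsto\mathcal C(gg'\,dq/q)$. The sheaf $\cB_\kappa$ is saturated in the first, and $q$-expansions show that its annihilator is $\ker\theta$. So its dual is the image of $\theta:\omega^{2-\kappa}\to\cB_{p+3-\kappa}$. This map is onto. Away from the supersingular points use $g=\theta(\theta^{p-2}g)$. At a supersingular point, $g\,dq/q$ is exact of order at least $\kappa-3$, and termwise integration gives a primitive of order at least $\kappa-2$.
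\end{proof}

For each $c\in\F_p$, the $c$-eigenspace of $\theta$ on $\Fb((t))$ is a line over $\Fb((t^p))$. An eigenvector $z$ has regular logarithmic derivative $c\,dq/q$, so its order is divisible by $p$. We can therefore choose a generator $z_c\in1+t\Fb\br t$ having no term $t^{pj}$ with $j>0$. Solving $dz_c=cz_c\,dq/q$ recursively with \eqref{eqn_local} gives, for $c\ne0$,
\begin{equation}\label{eqn_z}
z_c\in\Fb\br{t^{p-1},t^{p+1}},\qquad z_c=1+c't^{p+1}+\cdots\ \text{ with }c'\neq0.
\end{equation}
Let $M_c$ be the closed span of the $z_ct^{-pm}$ with $m\equiv\kappa_0\pmod 2$. Let $M_c^{\le m}$ be its subspace of elements with pole order at most $pm$. An element $g$ of the completion $\widehat\cD^{\kappa_0}$ is uniquely a sum $\sum_{c\ne0}g_c$ with $g_c\in M_c$. It lies in the completion of $\cL_m$ if and only if $g_c\in M_c^{\le m}$ for all $c$.

Put
\[
m^*=\frac{p-1}2,\qquad\kappa^*=\frac{p+3}2,\qquad\kappa(m)=pm-\frac{(p+1)(p-3)}2=\kappa^*+p(m-m^*).
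\]
Note that $\kappa(m)\equiv m+2\pmod{p-1}$. The next lemma is a local computation with theta cycles; compare \cite{Jo}.

\begin{lem}\label{lem_L_is_B}
If $\kappa(m)+2j\equiv\kappa_0\pmod{p-1}$, then $\theta^j$ is an isomorphism $\cB_{\kappa(m)}\to\cL_m$.
\end{lem}

\begin{proof}
The operator $\theta$ is bijective on the kernel of $U_p$ and preserves the pole conditions defining $\cL_m$. So we may assume $j=0$, and we work at a supersingular point.

Let $g\in\cL_m$. By \eqref{eqn_z} its exponents have the form $-pm+(p+1)\alpha+(p-1)\beta$ with $\alpha,\beta\ge0$. They are congruent to $-m-2$ modulo $p-1$, which forces $\alpha\ge(p-3)/2$. So $g\in\cB_{\kappa(m)}$.

Conversely, let $g\in\cB_{\kappa(m)}$, and suppose that the largest pole order among the $g_c$ is $p(m+2r)$ with $r\ge1$. Then some $\theta^hg$ with $0\le h\le p-2$ has exactly this pole order. Comparing weights gives $m+2r\equiv m+2+2h\pmod{p-1}$. Hence
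\[
h=\frac{p-3}2+r+\nu\,\frac{p-1}2\quad\text{for some }\nu\in\Z.
\]
The inequality $p(m+2r)\le\kappa(m)+(p+1)h$ forces $\nu\ge1$. Then $h>p-2$, a contradiction.
\end{proof}

\begin{cor}\label{cor_cohomology}
We have $H^0(\cL_m)=0$ for $m<m^*$ and $H^1(\cL_m)=0$ for $m>m^*$. If $\kappa^*+2j\equiv\kappa_0\pmod{p-1}$, then $H^0(\cL_{m^*})=\theta^jH^0(\cB_{\kappa^*})$, and $H^1(\cL_{m^*})$ has the same dimension.
\end{cor}

\begin{proof}
If $m<m^*$ then $\kappa(m)\le0$. If $m>m^*$ then $p+3-\kappa(m)\le0$. Finally $p+3-\kappa^*=\kappa^*$. Now apply the two lemmas.
\end{proof}

\subsection{The Action of the Quaternion Units}
Let $\fO$ be the endomorphism ring of a supersingular $p$-divisible group of height two over $\Fb$, and let $\fP$ be its maximal ideal. By the Serre--Tate theorem, $\fO^\times$ acts on $\Fb\br t$. The Kodaira--Spencer isomorphism involves the Weil pairing, so $\fO^\times$ multiplies $dq/q$ by the reduced norm or its inverse, according to convention. In particular $1+\fP$ commutes with $\theta$ and preserves each $M_c$. For $\gamma\in1+\fP$ write
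\[
\gamma(t)=t\,(1+b(\gamma)u+\cdots).
\]
Then $b:1+\fP\to\Fb$ is a homomorphism. It vanishes on $\gamma$ exactly when $\gamma$ lifts to the universal deformation over $\Fb[u]/(u^3)$. By Keating's theorem \cite{Ke}, this happens if and only if $\gamma\in1+\fP^2$. So $b$ is an injective additive function on $\fP/\fP^2\cong\F_{p^2}$.

The group $\F_{p^2}^\times\subset\fO^\times$ acts by conjugation on $\Hom(\fP/\fP^2,\Fb)$. It has exactly two eigenlines, spanned by the two field embeddings. It multiplies $b$ by scalars. Hence the two lines are spanned by $b$ and $b^p$, and conjugation by a uniformizer of $\fO$ exchanges them.

\begin{lem}\label{lem_uniserial}
Let $c\ne0$. For $\gamma\in1+\fP$ we have
\[
(\gamma-1)(z_ct^{-pm})\equiv\beta_m(\gamma)\,z_ct^{-p(m-2)}\pmod{M_c^{\le m-4}},\qquad
\beta_m=\begin{cases}c'b&p>3,\\c'b-mb^3&p=3.\end{cases}
\]
The only open bounded $(1+\fP)$-stable subspaces of $M_c$ are the $M_c^{\le m}$.
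\end{lem}

\begin{proof}
By \eqref{eqn_z} we have $\gamma(z_c)/z_c=1+c'b(\gamma)t^{2p}+\cdots$. Also $\gamma(t^{-pm})/t^{-pm}=1-mb(\gamma)^pt^{p(p-1)}+\cdots$. This gives the formula. Each $\beta_m$ is nonzero, since $b$ and $b^p$ are linearly independent. So a stable subspace containing an element of pole order $pm$ contains elements of pole orders $p(m-2),p(m-4),\dots$. If it is open, it then contains $M_c^{\le m}$.
\end{proof}

\subsection{The Special Fibers}
Put $\cE_i=\cF^i/\varpi\cF^{i+1}$. This is the image of $\cF^i$ in $\{|s|\le1\}/\{|s|<1\}$. So the $\cE_i$ form an increasing chain of torsion-free sheaves on $X_\infty$, and they agree away from the supersingular points. The map $s\mapsto\varpi^iws$ takes $\cF^i$, $\cF^{i-1}$ and $\varpi\cF^{i+1}$ to $\cF^{-i}$, $\varpi\cF^{-i+1}$ and $\cF^{-i-1}$. Hence
\begin{equation}\label{eqn_graded}
\cF^i/\cF^{i-1}\cong w^*\cE_{-i}\qquad\text{and}\qquad\cE_i/\cE_{i-1}\cong w^*(\cE_{-i}/\cE_{-i-1}).
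\end{equation}

Let $\mathbf v=\sum_ae_a$. Modulo $\varpi$ it is an eigenvector of $B_0$, with a character valued in $\F_p^\times$. For a rational section $s$ with $|s|\le1$, let $h(s)$ be the reduction of the $q$-expansion of $s(\mathbf v)$, and put
\[
\Phi(s)=h(s)^{p^n}\in\F((q)).
\]
The series $h(s)$ lies in the residue field of $L'$. It is an eigenvector of $\Gal(L'/L)$, with an $\F_p^\times$-valued character that does not depend on $s$. By (O1) it is purely inseparable over $\cI$. Since $\F((q))$ is separable over $\cI$, we get $\Phi(s)\in\cI$. Its exponents are prime to $p$. Thus $\Phi(s)\in\cD^{\kappa_0}$ for a class $\kappa_0$ that depends only on $\lambda$ and $k$. We use this class from now on.

\begin{prop}\label{prop_classification}
The map $\Phi$ identifies $\cE_i$ with $\cL_{m_i}$ for an integer $m_i$ that is independent of the tame level. The sequence $(m_i)$ is nondecreasing and unbounded in both directions.
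\end{prop}

\begin{proof}
\emph{The generic point.} By \eqref{eqn_orthogonal}, $\Phi$ is injective on $\cE_i$. It is semilinear for the $p^n$-th power map. The dimension of $\cD^{\kappa_0}$ over $\F(X_\infty)^{p^n}$ is $p^n-p^{n-1}=\dim\lambda$. So $\Phi$ is bijective at the generic point.

\emph{Ordinary points and cusps.} By (O2), if $s$ is a section of $\cF^i$ near such a point $x$, then $s(\mathbf v)$ is regular on $Y$ near the points of $y_\infty$ over $x$. So $\Phi(s)$ is regular over $x$. The same holds for the map $\Phi'$ defined on $\cF'_{2-k}$ by means of $\sum e_a^\vee$. On $q$-expansions one checks that
\[
\langle s,s'\rangle\equiv\mathcal C^n\bigl(\Phi(s)\Phi'(s')\,dq/q\bigr)\pmod\varpi.
\]
If $\Phi(s)$ is regular over $x$, then the right side is regular for every section $s'$ of $\cF'_{2-k}$ near $x$. By Proposition \ref{prop_duality}, the class of $s$ then lies in the stalk of $\cE_i$ at $x$.

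\emph{Supersingular points.} Let $\Lambda_x\subset\widehat\cD^{\kappa_0}$ be the image of the completion of $\cE_i$ at such a point $x$. It is open and bounded. It has two kinds of symmetry.

First, $\pi\cong\pi\otimes(\eta\circ\det)$ for a ramified quadratic character $\eta$. In the Kirillov model the intertwiner is multiplication by $\eta$, which sends $e_a$ to $\eta(a)e_a$. Let $\varepsilon$ be a locally constant function on $Y$, with values $\pm1$, that transforms under $J$ by $\eta\circ\det$. Then $s\mapsto\varepsilon\cdot(s\circ\eta)$ is an automorphism of $\cV_k$. It preserves $|s|$ and commutes with $w$ up to sign. Under $\Phi$ it becomes $\pm\theta^{(p-1)/2}$. So $\Lambda_x=\Lambda_x^+\oplus\Lambda_x^-$ is the sum of its eigenspaces for $\theta^{(p-1)/2}$.

Second, an isomorphism between the $p$-divisible groups at two supersingular points, possibly of different tame levels, identifies the completions of $X$, of $Y$ and of the Igusa curve over them. It respects $\omega$, the action of $\widetilde J$ and, by (O2), the $B_0$-orbit of $y_\infty$. So it respects the completions of the $\cF^i$. Since $\mathbf v$ is an eigenvector of $B_0$ modulo $\varpi$, it commutes with $\Phi$ up to a scalar in $\F_p^\times$. For elements of the pro-$p$ group $1+\fP$ this scalar is $1$.

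An element $d$ of the Galois group $\F_p^\times$ of the Igusa curve sends $M_c$ to $M_{cd^{\pm2}}$. Hence $g\mapsto g_c$ identifies the $\bigl(\frac cp\bigr)$-eigenspace of $\theta^{(p-1)/2}$ in $\widehat\cD^{\kappa_0}$ with $M_c$. By Lemma \ref{lem_uniserial}, each $\Lambda_x^\pm$ corresponds to some $M_c^{\le m}$. An element of $\fO^\times$ with non-square reduced norm exchanges $\Lambda_x^+$ and $\Lambda_x^-$, so $m$ is the same for both signs. All the $p$-divisible groups in question are isomorphic, so $m$ is independent of $x$ and of the tame level.

Finally, on the regular model over $\Z_p$, a local equation $u$ for $X_0$ restricts to a uniformizer on $X_\infty$. If $p\Oh=\varpi^e\Oh$, then $u\cF^i=\cF^{i-e}$ near $x$. So $m_{i-e}<m_i$.
\end{proof}

\begin{prop}\label{prop_no_jump}
If $m^*\equiv\kappa_0\pmod2$, then there is no $i$ with $m_{i-1}<m^*<m_i$.
\end{prop}

\begin{proof}
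Complete the second isomorphism in \eqref{eqn_graded} at a supersingular point. The map $w$ replaces the $p$-divisible group by its quotient under Frobenius. We thus get an isomorphism of representations of $1+\fP$ between the stalk of $\cL_{m_i}/\cL_{m_{i-1}}$ and the stalk of $\cL_{m_{-i}}/\cL_{m_{-i-1}}$, where the action on the second is conjugated by a uniformizer of $\fO$.

By Lemma \ref{lem_uniserial}, each side is a sum of two uniserial representations with trivial composition factors. Two consecutive factors of a summand form a nonsplit extension, which determines a line in $\Hom(1+\fP,\Fb)$. On the second side these lines are spanned by conjugates of the $\beta_m$, so each has a nonzero $b^p$-component. If $m_{i-1}<m^*<m_i$, then the line spanned by $\beta_{m^*+2}$ occurs on the first side. But $\beta_{m^*+2}=c'b$, even for $p=3$, where $m^*+2=3$. This contradicts the Krull--Schmidt theorem.
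\end{proof}

If $\kappa_0\equiv\kappa^*\pmod2$, fix $j$ with $\kappa^*+2j\equiv\kappa_0\pmod{p-1}$ and put $Z=\theta^jH^0(\cB_{\kappa^*})$. Otherwise put $Z=0$.

\begin{thm}\label{thm_iwahori}
There are integers $0\le i_0\le i_1$, independent of the tame level, with the following properties.
\begin{enumerate}
\item $H^1(X,\cF^{i_0})=0$.
\item The Hecke module $S^\circ/H^0(X,\cF^{i_0})$ has a filtration with $i_1-i_0$ graded pieces, each of which embeds in $Z$.
\item This Hecke module has a submodule isomorphic to $Z$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $i_0\ge0$ be minimal such that $m_{-i}\le m^*$ for all $i>i_0$. Let $i_1\ge0$ be minimal such that $m_{-i}<m^*$ for all $i>i_1$. By \eqref{eqn_graded} and Corollary \ref{cor_cohomology}, the sheaf $\cF^i/\cF^{i-1}$ has no $H^1$ for $0<i\le i_0$, and no $H^0$ for $i>i_1$. Together with Theorem \ref{thm_vanishing}, this gives (1) and $S^\circ=H^0(X,\cF^{i_1})$.

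For $i_0<i\le i_1$ we have $m_{-i}=m^*$. On global sections, $\Phi$ differs from $\phi$ modulo $\varpi$ by a power of Frobenius acting on coefficients, and this action preserves $Z$. So $s\mapsto\phi(\varpi^iws)\bmod\varpi$ is a Hecke equivariant embedding of $H^0(\cF^i)/H^0(\cF^{i-1})$ in $Z$. This proves (2).

For (3) we may assume $Z\neq0$. Then $H^1(\cL_{m^*})\ne0$, and so $H^1(\cL_m)\ne0$ for all $m\le m^*$. But $H^1(\cE_0)=0$, as $\cE_0$ is a quotient of $\cF^0$. Hence $m_0>m^*$, and therefore $m_{-i_0}>m^*$. Proposition \ref{prop_no_jump} gives $m_{-i_0-1}=m^*$. By (1), the embedding above is surjective for $i=i_0+1$.
\end{proof}

\section{Patching}\label{sec_patching}
In this section $\tau$ is arbitrary, $\rbar$ is semisimple and $R\ne0$. We take $\rhobar$ and $N$ as in Lemma \ref{lem_globalization}, and arrange that Assumption \ref{assumption_global} holds.

\subsection{Setup}
For $\ell\mid N$, every lift of $\rhobar|_{G_{\Q_\ell}}$ is a sum of two characters whose restrictions to inertia are Teichm\"uller lifts. Moreover $H^0(G_{\Q_\ell},{\rm ad}^0\rhobar(1))=0$. So we need no local condition at $\ell$, and these primes do not affect the Taylor--Wiles numerology.

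A \emph{Taylor--Wiles set} is a finite set $Q$ of primes $\ell\equiv1\pmod p$ such that $\rhobar(\Frob_\ell)$ has distinct eigenvalues, with a choice of one eigenvalue for each $\ell$. Let $\Delta_Q$ be the maximal $p$-quotient of $\prod_{\ell\in Q}(\Z/\ell)^\times$. Let $X_Q$ be the curve of \S\ref{subsec_setup} whose tame level is the kernel of $K_1(N)\cap K_0(\prod_Q\ell)\to\Delta_Q$. Let $\T_Q$ be the localization of its Hecke algebra $\T$ at the maximal ideal $\fm$ given by $\rhobar$ and the chosen eigenvalues. Let $R_Q$ be the ring $R_\Sigma(k,\tau)$, where $\Sigma$ consists of $Q$ and the divisors of $Np$.

The ring $\T_Q$ is reduced. It carries a deformation $\rho_Q$ of $\rhobar$ with determinant $\psi\delta$, where $\delta$ is valued in the diamond operators $\Delta_Q$. The twist $\rho_Q\otimes\delta^{-1/2}$ defines an $\Oh[\Delta_Q]$-algebra map $R_Q\to\T_Q$. This map is surjective. Indeed, $\rho_Q$ is defined over its image, and for $\ell\in Q$ or $\ell\mid N$ the operator $U_\ell$ is the eigenvalue of Frobenius on an unramified direct summand of $\rho_Q|_{G_{\Q_\ell}}$; compare \cite[\S4]{DDT}.

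A superscript $\Box$ denotes the addition of a framing at $p$, which adjoins three power series variables. We obtain a map $R\to\T_Q^\Box$. In the Iwahori case, $w$ acts by $\nu(p)$ on a form with local component $\pi\otimes(\nu\circ\det)$. So $\iota\in R[1/p]$ maps to $w$ times an element of $\Delta_Q$. Put $\T_{Q,i}=\T_Q[\varpi^i\iota]$, with $i=0$ if $\tau$ is reducible. Proposition \ref{prop_hecke} gives
\[
\T_{Q,i}=\Hom_\Oh\bigl(H^0(X_Q,\cF^i)_\fm,\Oh\bigr).
\]

\begin{lem}\label{lem_free}
If $H^1(X_Q,\cF^i)=0$, then $\T_{Q,i}$ is free over $\Oh[\Delta_Q]$, with coinvariants $\T_{\varnothing,i}$.
\end{lem}

\begin{proof}
Since $N\ge5$, the map $X_Q\to X_Q/\Delta_Q$ is \'etale, including at the cusps. The sheaf $\cF^i$ is $\Delta_Q$-equivariant and $\Oh$-flat, so its sections over a $\Delta_Q$-stable affine open set are flat over $\Oh[\Delta_Q]$. A \v Cech complex is then a finite right resolution of $H^0(X_Q,\cF^i)$ by flat modules. So this module is flat, hence free. The same holds for its localization at $\fm$ and for the dual of that.

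The coinvariants of $\T_{Q,i}$ are therefore $\Oh$-torsion free. They form the quotient of $\T_{Q,i}$ acting on the forms of level $K_0(\ell)$ at each $\ell\in Q$. These forms are old at $Q$, because the Frobenius eigenvalues are distinct and $\ell\equiv1\pmod p$. So this quotient is $\T_{\varnothing,i}$.
\end{proof}

\subsection{Patching the Hecke Algebras}
The proof of part (1) below is the argument of Emerton and Bao \cite[\S3]{Bao}, applied to our Hecke algebras.

\begin{thm}\label{thm_patching}
Let $i\ge0$, and suppose that $H^1(X_Q,\cF^i)=0$ for every $Q$.
\begin{enumerate}
\item The ring $R_i$ is a maximal Cohen--Macaulay $R$-module.
\item If an ideal of $R$ annihilates $(\T_{Q,i}/\T_Q)^\Box$ for every $Q$, then it annihilates $R_i/R$.
\end{enumerate}
\end{thm}

\begin{proof}
There are an integer $d\ge1$ and Taylor--Wiles sets $Q_h$, for $h\ge1$, each consisting of $d$ primes congruent to $1$ modulo $p^h$, such that $R_{Q_h}^\Box$ is a quotient of the $R$-algebra $R_\infty=R\br{x_1,\dots,x_{d-1}}$. See \cite[Theorem 2.49]{DDT} and \cite[Proposition 3.2.5]{Ki09a}. Let $S_\infty$ be the power series ring over $\Oh$ in the three framing variables and $d$ variables for $\Delta_{Q_h}$. Both $R_\infty$ and $S_\infty$ have dimension $d+4$. Put $R_{i,\infty}=R_i\otimes_RR_\infty$. We have surjections $R_{i,\infty}\to\T_{Q_h,i}^\Box$.

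By Lemma \ref{lem_free} we can patch the modules $\T_{Q_h,i}^\Box$ together with these surjections. We obtain a local homomorphism $S_\infty\to R_\infty$ and a quotient $M_\infty$ of $R_{i,\infty}$ with three properties. It is finite free over $S_\infty$. It surjects onto $\T_{\varnothing,i}^\Box$. For each open ideal $\mathfrak b\subset S_\infty$ there is an $h$ such that
\begin{equation}\label{eqn_approximation}
M_\infty/\mathfrak b=\T_{Q_h,i}^\Box/\mathfrak b\quad\text{as quotients of }R_{i,\infty}.
\end{equation}

The first property shows that $M_\infty$ is maximal Cohen--Macaulay over $R_\infty$, so its support is a union of irreducible components. Distinct components are disjoint in the generic fiber. By the second property and Corollary \ref{cor_components}, the support contains all of them. Now $R_{i,\infty}$ is reduced and $\Oh$-flat, with the same generic fiber as $R_\infty$. So $M_\infty=R_{i,\infty}$, which proves (1).

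By \eqref{eqn_approximation}, an ideal as in (2) annihilates $(R_{i,\infty}/R_\infty)/\mathfrak b$ for every $\mathfrak b$. By Krull's intersection theorem it annihilates $R_{i,\infty}/R_\infty$, and hence $R_i/R$.
\end{proof}

\section{Applications}\label{sec_applications}

\subsection{The Local Theorems}
A representation that is not semisimple has reducible, hence non-exceptional, semisimplification. By Proposition \ref{prop_semisimple} we may therefore assume that $\rbar$ is semisimple, and work in the setting of \S\ref{sec_patching}.

\begin{proof}[Proof of Theorem \ref{thm_extended}]
By Theorems \ref{thm_vanishing} and \ref{thm_patching}, the ring $R_0$ is Cohen--Macaulay. It has $R_\rbar(k,W)$ as a direct factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_inertial}]
If $\tau$ is reducible, this is Theorem \ref{thm_extended}. So let $\tau$ be irreducible. By Theorems \ref{thm_iwahori} and \ref{thm_patching}, the ring $R_{i_0}$ is Cohen--Macaulay. By Proposition \ref{prop_hecke}, the module $\T_{Q,i_0}/\T_Q$ is Pontryagin dual to $(S^\circ/H^0(X_Q,\cF^{i_0}))_\fm$.

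(1) We have $2\le\kappa^*\le p$. By Fontaine's theorem \cite[Theorem 2.6]{Ed}, a mod $p$ eigenform of weight $\kappa^*$ with $a_p=0$ is irreducible at $p$, with inertia acting by
\begin{equation}\label{eqn_inertia}
\epsilon_2^{(p+1)/2}\oplus\epsilon_2^{p(p+1)/2}.
\end{equation}
So $Z_\fm=0$ at every level $Q$ when $\rbar$ is not exceptional. Then $\T_{Q,i_0}=\T_Q$ by Theorem \ref{thm_iwahori}(2). Theorem \ref{thm_patching}(2), applied to the unit ideal, gives $R=R_{i_0}$.

(2) Let $\rbar$ be exceptional. We show that $R_{i_0}/R$ is nonzero and has dimension at most $3$.

By Corollary \ref{cor_components} we have $S^\circ_\fm\ne0$ at level $N$. So $\rhobar$ comes from a mod $p$ eigenform of level $N$ and weight congruent to $\kappa_0$, and $\det\rbar=\epsilon^{\kappa_0-1}$ on inertia. As $\rbar$ is exceptional, it follows that $\kappa_0\equiv\kappa^*\pmod2$. The representation \eqref{eqn_inertia} is unchanged by twisting with $\epsilon^{(p-1)/2}$. Hence, for the integer $j$ in the definition of $Z$, inertia acts on $\rbar\otimes\epsilon^{-j}$ by \eqref{eqn_inertia}. By the weight part of Serre's conjecture \cite[Theorem 4.5]{Ed}, $\rhobar\otimes\epsilon^{-j}$ comes from an eigenform of weight $\kappa^*$ and level $N$. It has $a_p=0$ because $\rbar$ is irreducible. So $Z_\fm\ne0$ at level $N$. Theorem \ref{thm_iwahori}(3) gives $\T_{\varnothing,i_0}\ne\T_\varnothing$, and therefore $R_{i_0}\ne R$.

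Let $R^{\rm cr}$ be the crystalline lifting ring of $\rbar\otimes\epsilon^{-j}$ with Hodge--Tate weights $\{0,\kappa^*-1\}$ and fixed determinant. By Fontaine--Laffaille theory it is a power series ring over $\Oh$ in four variables, one of which is the trace $\alpha_p$ of crystalline Frobenius; see \cite{FL} and \cite[\S2.3]{Bao}. Twisting by $\epsilon^j$ makes $R^{\rm cr}/(\varpi,\alpha_p)$ a three-dimensional quotient of the universal lifting ring of $\rbar$. Let $\mathfrak a\subset R$ be the image of its defining ideal, so that $\dim R/\mathfrak a\le3$.

Mod $p$ cusp forms of weight $\kappa^*\ge2$ lift to characteristic zero. There the Galois representations are crystalline and $\alpha_p$ acts as $T_p$. The twist by $\delta^{-1/2}$ is unramified at $p$ and multiplies $\alpha_p$ by a unit. Since $T_p$ kills $H^0(\cB_{\kappa^*})$, Theorem \ref{thm_iwahori}(2) shows that $\mathfrak a^{i_1-i_0}$ annihilates $(\T_{Q,i_0}/\T_Q)^\Box$ for every $Q$. By Theorem \ref{thm_patching}(2) it annihilates $R_{i_0}/R$.

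Let $\mathfrak p$ be a minimal prime in the support of $R_{i_0}/R$. It has height at least $2$, since $R$ is equidimensional of dimension $5$. The module $(R_{i_0})_{\mathfrak p}$ has positive depth, so the nonzero module $(R_{i_0}/R)_{\mathfrak p}$ embeds in $H^1_{\mathfrak p}(R_{\mathfrak p})$. Thus $R_{\mathfrak p}$ has depth at most one, and $R$ does not satisfy $(S_2)$.
\end{proof}

\subsection{Integral Modularity}

\begin{proof}[Proof of Theorem \ref{thm_global}]
Let $*\in\{W,\tau\}$, and assume as we may that $R_\rbar(k,*)\ne0$. By Theorem \ref{thm_finite}, the map $R_\Sigma(k,*)\to\T_\Sigma(k,*)$ is surjective and its kernel is the $p$-power torsion. By Theorems \ref{thm_extended} and \ref{thm_inertial}, it suffices to show that $R_\Sigma(k,*)$ is $\Oh$-flat if and only if $A=R_\rbar(k,*)\br{x_1,\dots,x_g}$ is Cohen--Macaulay. By \eqref{eqn_presentation} and finiteness, $(f_1,\dots,f_{g+4},\varpi)$ is a system of parameters of $A$.

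If $A$ is Cohen--Macaulay, this sequence is regular, so $R_\Sigma(k,*)$ is $\Oh$-flat. This direction is well known; see \cite[\S8]{HP}.

Conversely, $A[1/p]$ is regular, so the higher Koszul homology of $(f_1,\dots,f_{g+4})$ is killed by a power of $p$. The multiplicity of our system of parameters is the Euler characteristic of its Koszul complex, and so equals the $\Oh$-rank of $R_\Sigma(k,*)$. If $R_\Sigma(k,*)$ is $\Oh$-flat, this rank is the length of $A/(f_1,\dots,f_{g+4},\varpi)$. A local ring in which some parameter ideal has multiplicity equal to its colength is Cohen--Macaulay.
\end{proof}

\end{document}
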